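# Orthonormal bases attain the curvelet rate, cannot beat it, and cannot consist of curvelets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Curvelets and shearlets approximate images with C² edges at an essentially optimal rate, but they are redundant. We determine what happens without redundancy. We construct an orthonormal basis with the same rate. We prove that no Riesz basis consists of well-localized curvelets or shearlets. We also prove that no fixed basis, and no thresholding in a fixed frame, improves on the curvelet rate when the edges are smoother, even for indicator functions of discs.

## 1. The problem and the results

For β > 1, let E^β be the class of cartoons f₀ + f₁1_Ω. Here f₀, f₁ ∈ C^β are supported in [0,1]², the domain Ω ⊂ [0,1]² is star-shaped with C^β boundary, and all norms obey fixed bounds (see [G1, VP]). Let σ_N(f) be the L² error, not squared, of best N-term approximation. We use $\hat f(\xi)=\int f(x)e^{-2\pi i x\cdot\xi}dx$.

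### Previous results

- **Redundant frames.** Curvelets [CD] and shearlets [GL, KL] give error O(N⁻¹(log N)^{3/2}) on E². For 1 < β ≤ 2, α-curvelets with α = 1/β give O(N^{−β/2}(log N)^{(1+β)/2}) [G1].
- **Fixed bases.** The best bound on E² that I know of for a fixed basis of L²([0,1]²) is the wavelet rate N^{−1/2}. Bandlet bases do better, but they depend on the image [PM]. Unconditional bases for decomposition spaces are known for special coverings, most recently anisotropic α-coverings [N].
- **Obstructions.** Durand [Du] and Yin–Daubechies [YD] ruled out regular non-redundant directional filter banks for particular lattices and frequency partitions. Houska [H] ruled out well-behaved shearlet scaling functions. These results do not decide whether a curvelet or shearlet basis exists.
- **Smoother edges.** Schäfer [Sc] showed that thresholding in α-scaled systems cannot beat N⁻¹. For arbitrary systems, the known lower bound is Donoho's hypercube bound of order N^{−β/2} [D], which becomes empty as β → ∞.

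### New results

We use almost structured coverings (Q_i), their matrices T_i, and the decomposition spaces 𝒟(Q, L^p, ℓ^q_w) as defined in [VP, §2]. These spaces include all α-shearlet smoothness spaces.

**Theorem A (existence).**

(i) Let (Q_i) be an almost structured covering of an open set O ⊂ ℝ^d. The space H = {f ∈ L² : f̂ = 0 off O} has an orthonormal basis (b_{i,m}) of band-limited Schwartz functions such that, for f ∈ H, all 0 < p, q ≤ ∞ and all moderate weights w,
$$\|f\|_{\mathcal D(Q,L^p,\ell^q_w)}\asymp\Big\|\Big(w_i|\det T_i|^{\frac12-\frac1p}\,\|(\langle f,b_{i,m}\rangle)_m\|_{\ell^p}\Big)_i\Big\|_{\ell^q}.$$
For p, q < ∞ it is an unconditional basis of each of these spaces.

(ii) Let 1 < β ≤ 2. There is an orthonormal basis of L²([0,1]²) in which
$$\sigma_N(f)\lesssim N^{-\beta/2}(\log N)^{(1+\beta)/2}\qquad(f\in E^\beta,\ N\ge2).$$
Each element is a trigonometric polynomial with spectrum in some annulus R ≤ 1+|ξ| ≤ CR, with C fixed. There is also an orthonormal basis of L²(ℝ²), as in (i), in which this bound holds uniformly for all translates of all f ∈ E^β.

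Both formulations in (ii) exclude the trivial device of storing the redundancy of a frame outside the unit square.

**Theorem B (no directional basis).** Let (ψ_λ) be a Riesz basis of L²(ℝ²) with synthesis operator S, and put κ = ‖S‖‖S⁻¹‖. Suppose there are points x_λ such that
$$\sum_\lambda\int_{|x-x_\lambda|>\rho,\ \min(|x|,|x_\lambda|)\le R}|\psi_\lambda(x)|^2dx<\infty\quad\text{for all }\rho,R>0.\tag{1}$$
Let D be any disc, and let Γ_λ be any double cones with vertex 0 and half-angle 1/(7κ). Then
$$\sum_{x_\lambda\in D}\int_{\mathbb R^2\setminus\Gamma_\lambda}|\hat\psi_\lambda|^2=\infty.\tag{2}$$

No lattice, group or multiresolution structure is assumed.

**Corollary B′.** Let 0 < α < 1, L > 1/α, (2M+1)(1−α) > 2 and K > M+1. No Riesz basis of L²(ℝ²) has the form
$$\psi_\lambda(x)=s_\lambda^{(1+\alpha)/2}g_\lambda\big(\mathrm{diag}(s_\lambda,s_\lambda^\alpha)R_\lambda(x-x_\lambda)\big),$$
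with s_λ ≥ 1, rotations R_λ, and the uniform bounds
$$\int(1+|y|)^{2L}|g_\lambda|^2\lesssim1,\qquad|\hat g_\lambda(\eta)|\lesssim\frac{(s_\lambda^{-1}+|\eta_1|+s_\lambda^{\alpha-1}|\eta_2|)^M}{(1+|\eta|)^{K}}.\tag{3}$$

This covers all α-molecules [G2] of sufficient order. For curvelets and shearlets, α = ½ and (L, M, K) = (3, 2, 4) suffices.

**Theorem C (universal lower bound).** Let (φ_n) and (ψ_n) be any Bessel sequences in L²(ℝ²), and put
$$\varepsilon_N(f)=\inf\Big\{\Big\|f-\sum_{n\in A}t_n\langle f,\varphi_n\rangle\psi_n\Big\|_2:\ |A|\le N,\ |t_n|\le1\Big\}.$$
For almost every centre c and radius r, the disc D(c,r) satisfies
$$\limsup_{N\to\infty}N\,\varepsilon_N(1_{D(c,r)})>0 .$$

This applies to thresholding in any pair of dual frames. It also applies to best N-term approximation in any Riesz basis, because ε_N ≤ κσ_N when (φ_n) is the dual basis. The order N⁻¹ is attained (§4).

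**Corollary D.** Let β > 1. The supremum of the exponents s for which some orthonormal basis of L²([0,1]²) gives σ_N = O(N^{−s}) uniformly on E^β is min(β,2)/2.

### Method

The starting point is the idea of Voigtlaender and Pein [VP]. An ℓ^p Schur test, carried out in the affine coordinates of a frequency covering, shows that analysis sparsity and synthesis sparsity describe the same space.

For a Parseval frame, this makes the Gram projection and its complement bounded on all the spaces ℓ^p at once. We can then carry out Pełczyński's decomposition method [P] with unitary maps, and this removes the redundancy.

Theorem B combines a block Schur test with an index obstruction, analogous to the obstructions to localized Wannier bases [LT]. Theorem C pairs analysis with synthesis coefficients and sums Strichartz estimates over a Bessel family, in the spirit of [FS].

The elements of our bases are not uniformly concentrated near single points. Theorem B shows that some loss of localization is unavoidable. We make no claim about fast algorithms.

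## 2. Proof of Theorem A

Call a matrix *sparse* if, for every p > 0, its rows and columns are uniformly bounded in ℓ^p. Sums, products, adjoints and submatrices of sparse matrices are sparse. A sparse matrix is bounded on every ℓ^p, 0 < p ≤ ∞. This follows from the p-triangle inequality for p ≤ 1 and from Schur's test for p ≥ 1.

### 2.1 Removing redundancy

**Lemma 1.** Let (φ_λ)_{λ∈Λ} be a Parseval frame of a Hilbert space H, with analysis operator W. Let (u_{λ,n})_{λ∈Λ, n≥1} be orthonormal in H, with synthesis operator U. Write U_n e_λ = u_{λ,n}. Suppose WW\* and WU are sparse, and put
$$W_0=W(1-UU^*),\qquad P=W_0W_0^*=WW^*-(WU)(WU)^*.$$
Then the vectors
$$b_{\lambda,0}=W_0^*e_\lambda+U_1(1-P)e_\lambda,\qquad b_{\lambda,n}=U_nPe_\lambda+U_{n+1}(1-P)e_\lambda\quad(n\ge1)\tag{4}$$
form an orthonormal basis of H, and the matrix C = (⟨b_{λ,n}, φ_μ⟩) is sparse.

*Proof.* W₀ is a partial isometry with initial space H₀ = (ran U)^⊥ and range projection P. The synthesis operator of (4) is
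$$\mathcal S(c_0,c_1,\dots)=W_0^*c_0+\sum_{n\ge1}U_n\big((1-P)c_{n-1}+Pc_n\big).$$
Split each c_n orthogonally into Pc_n and (1−P)c_n. The component Pc₀ is mapped isometrically onto H₀. The pair ((1−P)c_{n−1}, Pc_n) is mapped isometrically onto ran U_n. Since H = H₀ ⊕ ⨁_n ran U_n, the operator 𝒮 is unitary.

Because WW₀\* = P, the matrix C = W𝒮 acts by
$$Cc=Pc_0+WU\big(((1-P)c_{n-1}+Pc_n)_{n\ge1}\big).$$
It is therefore sparse. ∎

Since W\*W = 1, the two coefficient sequences of any f ∈ H are related by
$$\mathcal S^*f=C^*Wf,\qquad Wf=C\,\mathcal S^*f.\tag{5}$$

### 2.2 The frame and the orthonormal family

Let 𝔹_r be the open ball of radius r about 0. A *window system* consists of countably many real functions θ_i ∈ C_c^∞(O), invertible matrices T_i and points ξ_i with the following properties. From now on Q_i denotes supp θ_i.

1. Σθ_i² = 1 on O.
2. ξ_i + T_i𝔹_{r₀} ⊂ Q_i ⊂ ξ_i + T_i𝔹_{R₀}. Each derivative of θ_i(ξ_i + T_i·) is bounded uniformly in i.
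3. Each Q_i meets at most N₀ of the sets Q_j, called its *neighbours*. For these, ‖T_i⁻¹T_j‖ ≤ C₀.

Every almost structured covering carries such a system. Take affine copies of finitely many bump functions and divide by the square root of the sum of their squares. The decomposition space quasi-norm is then equivalent to ‖(w_i‖ℱ⁻¹(θ_i f̂)‖_p)_i‖_q (cf. [BN]).

The α-curvelet windows of [G1] also form a window system. At scale j there are about 2^{j(1−α)} of them, and T_i is a rotation times diag(2^j, 2^{αj}).

A *packet family* is a family of the form
$$\hat g_{i,k}(\xi)=|\det A_i|^{-1/2}\gamma_i(\xi)e^{-2\pi ik\cdot A_i^{-1}\xi},\qquad k\in\mathbb Z^d.\tag{6}$$
We require that supp γ_i ⊂ Q_i, that each derivative of γ_i(ξ_i + T_i·) is uniformly bounded, and that T_i⁻¹A_i and its inverse are uniformly bounded.

**Lemma 2.** The cross-Gram matrix of two packet families is sparse, uniformly under translation of either family. Its (i,j) block vanishes unless i and j are neighbours.

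*Proof.* The second assertion is clear. For neighbours, substitute ξ = ξ_i + T_iη in the inner product and integrate by parts. For every m this gives
$$|\langle g_{i,k}(\cdot-x),g'_{j,l}\rangle|\lesssim_m\big(1+|T_i^{\mathsf T}x+(A_i^{-1}T_i)^{\mathsf T}k-(A_j'^{-1}T_i)^{\mathsf T}l|\big)^{-m}.$$
The matrices acting on k and l are uniformly bounded, with uniformly bounded inverses. Take mp > d and sum over k or over l. ∎

**The frame.** Take γ_i = θ_i and A_i = 3R₀T_i in (6), and call the resulting functions φ_{i,k}. The translates of Q_i by A_iℤ^d are disjoint. Fourier series therefore give
$$\sum_k|\langle f,\varphi_{i,k}\rangle|^2=\|\theta_i\hat f\|_2^2,$$
so (φ_{i,k}) is a Parseval frame of H.

**The orthonormal family.** Fix r < r₀/2 with N₀((C₀+1)r)^d < (r₀/2)^d. We choose pairwise disjoint ellipsoids ζ_i + T_i𝔹_r ⊂ Q_i inductively.

In the normalized coordinates of Q_i, the earlier ellipsoids that meet Q_i lie in at most N₀ balls of radius C₀r. By comparing volumes, some point of 𝔹_{r₀/2} has distance at least (C₀+1)r from all their centres. This point determines ζ_i.

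Fix h ∈ C_c^∞((−1,1)^d) with Σ_{m∈ℤ^d}|h(·+m)|² = 1. In (6), use the matrices Ã_i = (r/2d)T_i and the windows γ_i(ξ) = h(Ã_i⁻¹(ξ−ζ_i)). Call the resulting functions v_{i,k}.

For fixed i they are orthonormal, by the identity for h. For different i their spectra lie in disjoint ellipsoids. So the whole family is orthonormal.

### 2.3 Proof of (i)

For λ = (i,k) and n ≥ 1, put
$$u_{\lambda,n}=v_{i,\;2^nk+2^{n-1}(1,0,\dots,0)}.$$
These indices are distinct. By Lemma 2, Lemma 1 applies and gives an orthonormal basis. We write it as (b_{i,m}) with m = (k,n).

By the estimate in Lemma 2, each column of U\*W\* and of P involves finitely many windows and decays rapidly in the translation index. The Schwartz seminorms of v_{j,l} grow polynomially in l. Hence each function in (4) is a band-limited Schwartz function.

The Plancherel–Pólya inequality [T, §1.3.3] states that ‖F‖_p ≍ ‖(F(k))_{k∈ℤ^d}‖_{ℓ^p} for 0 < p ≤ ∞, whenever F ∈ L² has spectrum in a ball of radius 1/3. After a linear change of variables,
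$$\|\mathcal F^{-1}(\theta_i\hat f)\|_p\asymp|\det T_i|^{1/2-1/p}\,\|(\langle f,\varphi_{i,k}\rangle)_k\|_{\ell^p}.$$
Thus ‖f‖_𝒟 ≍ ‖Wf‖_Y, where Y is the weighted ℓ^q(ℓ^p) quasi-norm in the theorem.

The blocks of C and C\* are uniformly bounded on ℓ^p. They vanish unless their two window indices are within three neighbour steps of each other. Since the weights are moderate, C and C\* are bounded for Y. Now (5) gives the asserted equivalence.

For p, q < ∞, the space H ∩ 𝒟 is dense in the complete space 𝒟, and finite sequences are dense in Y. The coefficient map therefore extends to an isomorphism of 𝒟 onto Y that sends the b_{i,m} to the unit vectors. ∎

### 2.4 Proof of (ii)

We use the α-curvelet windows with α = 1/β. On ℝ² we take the basis just constructed.

**The basis on the square.** Identify [0,1]² with the torus. Redefine A_i by rounding the entries of K₁T_i to integers, where K₁ is a large constant. At scales j ≥ j₀, redefine Ã_i by rounding the entries of (r/4)T_i. We use no v_{i,k} at lower scales.

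Since ‖T_i⁻¹‖ ≲ 2^{−αj},
$$T_i^{-1}A_i=K_1I+O(1),\qquad T_i^{-1}\tilde A_i=\tfrac r4I+O(2^{-\alpha j}).$$
For large K₁ and j₀, the construction of §2.2 therefore still gives a Parseval frame and an orthonormal family, and both are packet families.

Periodize both families over ℤ². When the matrix A in (6) has integer entries, an integer translation changes k by an element of Aᵀℤ². We keep one k from each coset.

The periodized functions have Fourier coefficients (6), with ξ ∈ ℤ². The functions |det A|^{−1/2}e^{−2πik·A⁻¹ξ} form an orthonormal basis of ℓ²(ℤ²/Aℤ²). So the arguments of §2.2 give a Parseval frame and an orthonormal family on the torus.

A row or column of a periodic Gram matrix is obtained by summing a row or column of the original matrix over cosets. This does not increase ℓ^p quasi-norms for p ≤ 1. Hence the periodic Gram matrices are sparse.

At scale j the frame has at most C₁4^j elements. For j ≥ j₀ the orthonormal family has at least c₁4^j elements. Choose an integer t ≥ j₀ with C₁Σ_{n≥1}4^{−tn} ≤ c₁. We can then assign distinct members u_{λ,n} of the orthonormal family to all pairs (λ,n), in such a way that u_{λ,n} has scale j + tn when λ has scale j.

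Lemma 1 now gives an orthonormal basis. By (4), b_{λ,n} involves only the scales j + tn + O(1). This proves the assertion about spectra.

**The rate.** Let c\* denote the decreasing rearrangement of |c|. By [G1, Theorem 4.2], which for β = 2 is due to [CD], the coefficients c of f ∈ E^β in the α-curvelet Parseval frame satisfy
$$c_n^*\lesssim n^{-\gamma}(1+\log n)^{\gamma'},\qquad\gamma=\gamma'=(1+\beta)/2>1.\tag{7}$$
That frame is a packet family.

By Lemma 2 and (5), the coefficients of f in our basis are Mc, for a matrix M that is bounded on ℓ^p for every p ≤ 1. On the torus, M includes the summation over cosets. On ℝ², the same holds uniformly for all translates of f.

Fix p < 1/γ. Write c = c′ + c″, where c′ consists of the n largest entries. Then
$$(Mc)^*_{2n}\le n^{-1/p}\|Mc'\|_p+n^{-1}\|Mc''\|_1\lesssim n^{-\gamma}(1+\log n)^{\gamma'}.\tag{8}$$
Summing the squares of the rearranged coefficients beyond the N-th gives the stated rate. ∎

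## 3. Proof of Theorem B

Identify ℝ² with ℂ. The Beurling transform B is the unitary Fourier multiplier with symbol $\bar\xi/\xi$. Its symbol depends only on the line through ξ, and
$$B\bar\partial=\partial,\qquad\partial B^*=\bar\partial.$$

We show that a basis violating (2) would almost diagonalize both B and all multiplication operators with coefficients in C₀. We also build from these operators one that cannot have index zero.

### 3.1 An operator that is injective but not surjective

Let E(z) be the orthogonal projection of ℂ² onto the line spanned by (1,z), the Bott projection. On L²(ℂ;ℂ²), put
$$V=B^*E+(1-E).$$

**Lemma 3.** V is injective but not surjective.

*Proof.* Suppose VG = 0. Write $EG=s\,(1,z)$ and $(1-E)G=t\,(-\bar z,1)$, with s, t ∈ L². Applying ∂ to VG = 0 gives, in the sense of distributions,
$$(\bar\partial s)(1,z)+(\partial t)(-\bar z,1)=0.$$
The two vectors form a smooth frame of ℂ². Hence $\bar\partial s=\partial t=0$, and the Fourier transform gives s = t = 0.

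Next let Φ = (1,z)/(1+|z|²). Both derivatives
$$\bar\partial\Phi=\frac{-z\,(1,z)}{(1+|z|^2)^2},\qquad\partial\Phi=\frac{(-\bar z,1)}{(1+|z|^2)^2}$$
lie in L². The first takes values in ran E and the second in ker E. Therefore
$$V^*\bar\partial\Phi=E\,\partial\Phi+(1-E)\bar\partial\Phi=0.$$
So V\* has a nonzero kernel. ∎

B commutes with translations and dilations. The lemma therefore remains true when E(z) is replaced by E((z−z₀)/δ).

### 3.2 Almost diagonalization

Write ‖·‖_e for the norm modulo compact operators. Let (X_m) and (Y_m) be finite families of orthogonal projections, each summing to the identity, and let a_m be scalars. For a bounded operator S, the operator (Σa_mX_m)S − S(Σa_mY_m) has the blocks (a_m−a_n)X_mSY_n.

Suppose each row and each column contains at most ν noncompact blocks, each of norm at most η. Discarding the compact blocks and applying Schur's test gives
$$\Big\|\Big(\sum a_mX_m\Big)S-S\Big(\sum a_mY_m\Big)\Big\|_e\le\nu\eta.\tag{9}$$

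Now let S be as in Theorem B, and suppose that the sum in (2) is finite. For a function a, let a′ be the diagonal operator with entries a(x_λ).

**Step 1. For a ∈ C₀(ℝ²), the operator aS − Sa′ is compact.**

By uniform approximation we may assume that a has compact support. Partition a large box into squares of side ρ, with a vanishing on the outermost squares. Take the complement of the box as one further cell. Let a_m be a value of a on cell m.

Let X_m be multiplication by the indicator of cell m, and let Y_m be the projection onto the indices λ with x_λ in that cell. By (1), X_mSY_n is Hilbert–Schmidt unless the two cells touch. Blocks between the unbounded cell and the cells touching it have a_m − a_n = 0.

Let ω be the modulus of continuity of a. Then (9) applies with ν = 8 and η = ω(2ρ)‖S‖. Adding the two errors from replacing a by a step function gives
$$\|aS-Sa'\|_e\le10\,\omega(2\rho)\|S\|.$$
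Let ρ → 0.

**Step 2. The Beurling transform.**

Let ϑ_λ ∈ ℝ/πℤ be the axis of Γ_λ, and put Ω = diag(e^{−2iϑ_λ}). Let Y_D be the projection onto the indices with x_λ ∈ D. Put h = π/⌊7πκ⌋, so that h ≥ 1/(7κ) and 6hκ < 1. We claim that
$$\|(B^{\pm1}S-S\Omega^{\pm1})Y_D\|_e\le6h\|S\|.\tag{10}$$

Partition ℝ/πℤ into arcs of length h. Let X_m be the Fourier projection onto the m-th double sector. Let Y_m select the indices with ϑ_λ in the m-th arc. Let a_m be the value of e^{∓2iϑ} at the midpoint of that arc.

If two arcs are neither equal nor adjacent, then X_mSY_DY_n is Hilbert–Schmidt, because the sum in (2) is finite. So (9) applies to SY_D with ν = 2 and η = 2h‖S‖. Replacing B^{±1} and Ω^{±1} by their step approximations costs at most h‖S‖ each. This proves (10).

### 3.3 The contradiction

Let z₀ be the centre of D, and use the projection E((z−z₀)/δ) in the definition of V. Put F = E − diag(0,1).

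The entries of F lie in C₀. We have ‖F(z)‖ ≤ 1, since F(z) is a difference of orthogonal projections. Also τ := sup_{z∉D}‖F(z)‖ tends to 0 as δ → 0.

Direct multiplication gives
$$V_1:=\mathrm{diag}(1,B)\,V=1+MF,\qquad M=\mathrm{diag}(B^*-1,\ 1-B).$$
Define the discrete counterpart on ℓ² ⊗ ℂ² by
$$\Sigma=1+M'F',\qquad M'=\mathrm{diag}(\Omega^*-1,\ 1-\Omega).$$
With ω_λ = e^{−2iϑ_λ}, the λ-th diagonal block of Σ is
$$\mathrm{diag}(1,\omega_\lambda)\big(\bar\omega_\lambda E(x_\lambda)+1-E(x_\lambda)\big).$$
Each block is unitary, so Σ is unitary.

Let S act componentwise. By Step 1, V₁S − SΣ equals (MS − SM′)F′ modulo compact operators. Split F′ into Y_DF′ and (1−Y_D)F′, and apply (10). For small δ this gives
$$\|S^{-1}V_1S-\Sigma\|_e\le\kappa(6h+2\tau)<1.$$

Thus S⁻¹V₁S is a compact perturbation of an invertible operator. Hence V is Fredholm of index zero. An injective operator of index zero is surjective, which contradicts Lemma 3. ∎

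### 3.4 Proof of Corollary B′

Suppose such a Riesz basis exists. By (3),
$$\int_{|x-x_\lambda|>r}|\psi_\lambda|^2\lesssim(s_\lambda^\alpha r)^{-2L},\qquad\int_{|\xi|>rs_\lambda}|\hat\psi_\lambda|^2\lesssim r^{-2(K-M-1)}.\tag{11}$$

**Counting.** For any x₀ and s ≥ 1, only O(s²) indices satisfy |x_λ−x₀| ≤ 1 and s_λ ≤ s.

To see this, let Π be the Fourier projection onto |ξ| ≤ rs, followed by multiplication by 1_{D(x₀,r+1)}. The norms ‖ψ_λ‖ are bounded below. For a large fixed r, (11) therefore gives ‖Πψ_λ‖ ≳ 1 for all these indices. On the other hand,
$$\sum_\lambda\|\Pi\psi_\lambda\|^2\le\|S\|^2\|\Pi\|_{HS}^2\lesssim s^2.$$

**Condition (1) holds.** Group the indices by 2^j ≤ s_λ < 2^{j+1} and by the unit square m + [0,1)² that contains x_λ. By (11) and the count, the sum in (1) is at most
$$C_{\rho,R}\sum_{j\ge0}\sum_{m\in\mathbb Z^2}2^{2j}\,2^{-2\alpha Lj}(1+|m|)^{-2L}<\infty.$$

**The sum in (2) is finite.** Let Γ_λ have axis R_λ⁻¹(1,0), and put t = s_λ^{α−1}. In the variable η = diag(s_λ, s_λ^α)⁻¹R_λξ, the complement of Γ_λ lies in the set |η₁| ≤ C_κ t|η₂|.

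This set is a double sector of angle O(t), and on it |ĝ_λ(η)| ≲ t^M(1+|η|)^{M−K}. The integral in (2) is therefore O(t^{2M+1}). By the count, the sum is at most
$$C\sum_{j\ge0}2^{2j}\,2^{-j(1-\alpha)(2M+1)}<\infty.$$
This contradicts Theorem B. ∎

**Shearlets.** For |ℓ| ≲ s^{1−α}, Gram–Schmidt on the rows gives
$$\begin{pmatrix}1&\ell\\0&1\end{pmatrix}\mathrm{diag}(s,s^\alpha)=G\,\mathrm{diag}(s,s^\alpha)R.$$
Here R is a rotation. The matrix G is lower triangular, bounded with bounded inverse, and its off-diagonal entry is O(s^{α−1}).

So for α = ½, condition (3) holds for the shearlets of any generator ψ satisfying
$$(1+|x|)^3\psi\in L^2,\qquad|\hat\psi(\xi)|\lesssim\xi_1^2(1+|\xi|)^{-4}.$$
The second cone is symmetric. The low-pass generator needs the same spatial decay, and Fourier decay O((1+|ξ|)⁻²). No subfamily of such a cone-adapted system is a Riesz basis, whatever the sampling set.

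## 4. Proof of Theorem C

Let w = (c,r) range over a compact box 𝒲 ⊂ ℝ² × (0,∞), and put f_w = 1_{D(c,r)}. Constants may depend on 𝒲 and on the Bessel bounds.

We have $\hat f_w(\xi)=e^{-2\pi ic\cdot\xi}m_r(|\xi|)$, where
$$m_r(\rho)=\frac{rJ_1(2\pi r\rho)}{\rho}=\frac{\sqrt r}{\pi}\rho^{-3/2}\cos\Big(2\pi r\rho-\frac{3\pi}4\Big)+O(\rho^{-5/2})\quad(\rho\ge1).\tag{12}$$
Let P_j be the Fourier projection onto 2^j ≤ |ξ| < 2^{j+1}. For large j, uniformly in w,
$$\|P_jf_w\|_2^2\asymp2^{-j}.\tag{13}$$

**Step 1. Integrals over discs.** Put 𝒜u(w) = ⟨u, f_w⟩. We claim that
$$\|\mathcal Au\|_{L^2(\mathcal W)}\lesssim\|u\|_{H^{-3/2}},\qquad\|\mathcal Au\|_{L^6(\mathcal W)}\lesssim\|u\|_{H^{-1}}.\tag{14}$$

For fixed r, 𝒜 is the Fourier multiplier m_r. The first bound follows from Plancherel's theorem.

For the second, apply the Strichartz estimate [St]
$$\|e^{it\sqrt{-\Delta}}v\|_{L^6(\mathbb R^{2+1})}\lesssim\|v\|_{\dot H^{1/2}(\mathbb R^2)}$$
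to the two exponentials in the main term of (12), with t = ±r. The remainder, including the frequencies ρ < 1, is O((1+ρ)^{−5/2}). It maps H⁻¹ into H^{3/2} ⊂ L⁶, uniformly in r. This proves (14).

By Hölder's inequality, ‖·‖₃ ≤ ‖·‖₂^{1/2}‖·‖₆^{1/2}. Hence
$$\|\mathcal AP_ju\|_{L^3(\mathcal W)}\lesssim2^{-5j/4}\|P_ju\|_2.\tag{15}$$

**Step 2. Pairing analysis with synthesis.** Let χ be the indicator of a square containing all the discs. Let Π_J be the Fourier projection onto |ξ| < 4^J. Define
$$a_n(w)=\langle f_w,\Pi_J(\chi\varphi_n)\rangle,\qquad b_{n,j}(w)=\langle\psi_n,P_jf_w\rangle.$$
Since χf_w = f_w, we have ⟨f_w,φ_n⟩ − a_n = ⟨χ(1−Π_J)f_w, φ_n⟩. The Bessel inequalities and (13) give
$$\|(\langle f_w,\varphi_n\rangle-a_n)_n\|_{\ell^2}\lesssim2^{-J},\qquad\|(b_{n,j})_n\|_{\ell^2}\lesssim2^{-j/2}.\tag{16}$$

The Bessel inequality applied to χ(x)e^{2πix·ξ} gives $\sum_n|\widehat{\chi\varphi_n}(\xi)|^2\lesssim1$ for every ξ. By (14),
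$$\sum_n\|a_n\|_{L^6(\mathcal W)}^2\lesssim\int_{|\xi|<4^J}\frac{d\xi}{1+|\xi|^2}\lesssim J.$$
By (15), for each n,
$$\sum_j2^{5j/2}\|b_{n,j}\|_{L^3(\mathcal W)}^2\lesssim\|\psi_n\|_2^2\lesssim1.$$
Put
$$Z_J(w)=\frac1J\sum_{j=1}^J2^{5j/2}\sum_n|a_n(w)\,b_{n,j}(w)|^2.$$
Since 1/2 = 1/6 + 1/3, Hölder's inequality and the last two estimates give ∫_𝒲 Z_J ≲ 1, uniformly in J.

**Step 3. Selecting scales.** By Fatou's lemma, for almost every w there is a finite K ≥ 1 with Z_J(w) ≤ K for infinitely many J. Fix such a w and write f = f_w. For each such J, some j ∈ [J/2, J] satisfies
$$\sum_n|a_nb_{n,j}|^2\le2K\,2^{-5j/2}.$$

Let g = Σ_{n∈A} t_n⟨f,φ_n⟩ψ_n, with |A| ≤ N and |t_n| ≤ 1. The Cauchy–Schwarz inequality and (16) give
$$|\langle g,P_jf\rangle|\le(2KN)^{1/2}2^{-5j/4}+C\,2^{-3j/2}.$$

Take N = ⌊δ2^{j/2}⌋, with δ > 0 small in terms of K. For large J, (13) shows that the right side is at most ½‖P_jf‖². Since ⟨f,P_jf⟩ = ‖P_jf‖², we obtain
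$$\|f-g\|_2\ge\tfrac12\|P_jf\|_2\gtrsim2^{-j/2}\gtrsim\delta/N.$$
This holds for arbitrarily large N. Countably many boxes 𝒲 cover all discs, so the theorem follows. ∎

**Sharpness.** The bases of Theorem A(ii) with β = 2 give σ_N(1_D) = O(N⁻¹) for every disc D in their domain.

Indeed, for ρ ≥ 1 we have m_r(ρ) = Σ_± a_±(ρ)e^{±2πirρ}, with symbols a_± of order −3/2. On a parabolic wedge with direction ω, the function |ξ| − |ω·ξ| has uniformly bounded derivatives in normalized coordinates. Integration by parts, as in Lemma 2, shows that each of the O(2^{j/2}) wedges at scale j carries coefficients of ℓ^{1/3} quasi-norm O(2^{−3j/4}).

The number of coefficients exceeding t is therefore at most
$$C\sum_{2^{-3j/4}\gtrsim t}2^{j/2}\big(2^{-3j/4}/t\big)^{1/3}\lesssim t^{-2/3}.$$
This is the bound (7) with γ = 3/2 and γ′ = 0, and (8) gives the claim.

**Proof of Corollary D.** Theorem A(ii), applied with min(β,2), attains every s < min(β,2)/2.

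The class E^β contains a fixed nonzero multiple of 1_D for an open set of discs D. Theorem C, applied to the basis extended by zero, therefore excludes s > 1.

The exclusion of s > β/2 is Donoho's hypercube argument [D]. The class contains all sums Σ_{m≤M} ±g_m of disjointly supported smooth bumps of norm δ ≍ M^{−(1+β)/2}. For any orthonormal basis (b_n), the numbers y_n = Σ_m|⟨g_m,b_n⟩|² are at most δ² and sum to Mδ².

For p < 2, Khintchine's inequality shows that the coefficient sequence c of some such sum satisfies
$$\|c\|_p^p\gtrsim\sum_ny_n^{p/2}\ge M\delta^p.$$
This is unbounded as M → ∞ when p < 2/(1+β). A uniform rate N^{−s} with s > β/2 would bound the coefficients in ℓ^p for some such p, which is a contradiction. ∎

## References

- [BN] L. Borup, M. Nielsen, Frame decomposition of decomposition spaces, *J. Fourier Anal. Appl.* 13 (2007).
- [CD] E. Candès, D. Donoho, New tight frames of curvelets and optimal representations of objects with piecewise C² singularities, *Comm. Pure Appl. Math.* 57 (2004).
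- [D] D. Donoho, Sparse components of images and optimal atomic decompositions, *Constr. Approx.* 17 (2001).
- [Du] S. Durand, M-band filtering and nonredundant directional wavelets, *Appl. Comput. Harmon. Anal.* 22 (2007).
- [FS] R. Frank, J. Sabin, Restriction theorems for orthonormal functions, Strichartz inequalities, and uniform Sobolev estimates, *Amer. J. Math.* 139 (2017).
- [G1] P. Grohs, S. Keiper, G. Kutyniok, M. Schäfer, Cartoon approximation with α-curvelets, *J. Fourier Anal. Appl.* 22 (2016); arXiv:1404.1043.
- [G2] P. Grohs, S. Keiper, G. Kutyniok, M. Schäfer, α-Molecules, *Appl. Comput. Harmon. Anal.* 41 (2016).
- [GL] K. Guo, D. Labate, Optimally sparse multidimensional representation using shearlets, *SIAM J. Math. Anal.* 39 (2007).
- [H] R. Houska, The nonexistence of shearlet scaling functions, *Appl. Comput. Harmon. Anal.* 32 (2012).
- [KL] G. Kutyniok, W.-Q Lim, Compactly supported shearlets are optimally sparse, *J. Approx. Theory* 163 (2011).
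- [LT] M. Ludewig, G. C. Thiang, Large-scale geometry obstructs localization, *J. Math. Phys.* 63 (2022).
- [N] M. Nielsen, Painless construction of unconditional bases for anisotropic modulation and Triebel–Lizorkin type spaces, arXiv:2503.16995.
- [P] A. Pełczyński, Projections in certain Banach spaces, *Studia Math.* 19 (1960).
- [PM] G. Peyré, S. Mallat, Orthogonal bandlet bases for geometric images approximation, *Comm. Pure Appl. Math.* 61 (2008).
- [Sc] M. Schäfer, The role of α-scaling for cartoon approximation, preprint (2016).
- [St] R. Strichartz, Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations, *Duke Math. J.* 44 (1977).
- [T] H. Triebel, *Theory of Function Spaces*, Birkhäuser, 1983.
- [VP] F. Voigtlaender, A. Pein, Analysis vs. synthesis sparsity for α-shearlets, arXiv:1702.03559.
- [YD] R. Yin, I. Daubechies, Directional wavelet bases constructions with dyadic quincunx subsampling, arXiv:1602.05469.
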